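\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rne}{\operatorname{rne}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Robust computation and generic Julia sets]{Robust computation and the Julia sets of generic endomorphisms of Oka-Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every algorithm can be run by a polynomial map of $\C^d$, $d\geq 2$, on a compact set, in a way that survives all sufficiently small holomorphic perturbations. The inputs move by a bi-Lipschitz holomorphic motion. We deduce that the Julia set of a generic endomorphism of an Oka-Stein manifold of dimension at least 2, although nowhere dense, has positive volume near each of its points. For a generic endomorphism of $\C^d$, drawing the Julia set is exactly as hard as the halting problem. Thus neither the basins of attraction nor any other effective criterion can exhaust the Fatou set. We also obtain open sets of endomorphisms of $\mathbb P^d$ in which every map has a basin boundary of positive volume and almost every map has a non-computable Julia set. Moore's conjecture that universal computation is unstable fails for holomorphic perturbations.
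\end{abstract}

\maketitle

\section{Introduction and main theorem}

\noindent
Arosio and L\'arusson \cite{AL} described the dynamics of a generic endomorphism $f$ of an Oka-Stein manifold $X$, such as $\C^d$ or a connected linear algebraic group. Its Julia set is nowhere dense and is the closure of the repelling periodic points. Its Fatou set consists of the points whose orbits stay bounded under perturbation. They asked whether the Fatou set is simply the union of the basins of attraction. For $X=\C$ it is, by \cite[Section 3]{AL} and the recent proofs that entire functions have no wandering domains with bounded orbit \cite{DPU, PRW, Ye}.

Behind the question lies the hope that genericity removes the pathologies of individual maps. Among the most serious of these are nowhere dense Julia sets of positive area \cite{BC, AvL} and Julia sets that no computer can draw \cite{BY}. These examples require carefully chosen parameters, as do the bounded wandering domains found in dimension 2 in \cite{ABDPR, BB}.

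We show that in dimension at least 2, both pathologies are generic. The reason is that whatever an algorithm can do, an open set of holomorphic maps can do. We use the following terminology.
\begin{itemize}
\item $\End X$ carries the compact-open topology, and a property is generic if it holds on a residual set. The Fatou and Julia sets of $f$ are $F_f$ and $J_f$. A point lies in $\rne(f)\subset F_f$ if the orbits of all nearby points under all nearby maps stay in one compact set.
\item $|\cdot|$ is the maximum norm on $\C^d$, and $\B(r)=\{|z|\leq r\}$. A \emph{box} is a product of $d$ closed rectangles with rational vertices and sides parallel to the axes.
\item An \emph{input scheme} is a computable family of boxes $Q_w\subset\B(\frac14)$, indexed by the finite binary words, with $Q_{w0}, Q_{w1}\subset Q_w^\circ$. We require some factor of $Q_{w0}$ to be disjoint from the corresponding factor of $Q_{w1}$ and from its complex conjugate. A point of $Q_w$ is said to have the initial digits $w$.
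\item An \emph{algorithm} is a Turing machine that may ask for binary digits, one at a time, and may halt with output $0$ or $1$. A point of $Q_\varnothing$ is an \emph{input} if it has all the digits that the algorithm asks of it.
\item A \emph{picture} of $J_f$ assigns $0$ or $1$ to each rational ball. It assigns $1$ if the ball meets $J_f$, and $0$ if the concentric ball of twice the radius does not. As in \cite{BY}, $J_f$ is \emph{computable from} $f$ if some Turing machine produces a picture of it whenever it is supplied with arbitrarily good approximations of $f$.
\end{itemize}

Here is the main theorem.

\begin{theorem}\label{t:main}
Let $d\geq 2$. Fix an algorithm and an input scheme, and let $I$ be the set of inputs. There are a polynomial map $f_0:\C^d\to\C^d$ with rational coefficients, a compact set $K\subset\C^d$, and $\epsilon>0$ with the following property. Every map $g$, holomorphic near $K$, with $\sup_K|g-f_0|<\epsilon$ has distinct attracting fixed points $s_0, s_1$ and admits a map $\Phi_g:I\to K$ such that:
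\begin{enumerate}
\item[(a)] $\Phi_g-\id$ is $\frac12$-Lipschitz. The point $\Phi_g(x)$ depends holomorphically on $g$, is real if $g$ and $x$ are, and can be computed from $g$ and $x$ when $x$ is rational.
\item[(b)] The orbit of $\Phi_g(x)$ stays in $K$. If the algorithm halts on $x$ with output $i$, the orbit converges to $s_i$. If it does not halt, the orbit is not attracted to any attracting cycle.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:generic}
Let $X$ be an Oka-Stein manifold of dimension $d\geq 2$. The following hold for a generic $f\in\End X$.
\begin{enumerate}
\item[(a)] Every open set that meets $J_f$ meets it in a set of positive volume.
\item[(b)] For every algorithm and input scheme, the conclusions of Theorem \ref{t:main} hold for $f$ in some chart. In particular, $F_f$ is not the union of the basins of attraction.
\item[(c)] If $X=\C^d$, then $J_f$ is not computable from $f$. More precisely, given $f$, any picture of $J_f$ solves the halting problem, and a solution of the halting problem yields a picture of $J_f$.
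\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:projective}
Let $d\geq 2$. In every sufficiently large degree there is a nonempty open set of endomorphisms of $\mathbb P^d$, each having a basin of attraction whose boundary has positive volume. For almost every $f$ in this set, and for every $f$ in it with algebraic coefficients, $J_f$ is not computable from $f$. The same holds for polynomial maps of $\C^d$.
\end{corollary}

\begin{remark}
(a) Theorem \ref{t:generic}(b) answers the question of \cite{AL} in the negative, and part (c) shows that the proposed description cannot be repaired. Membership in a basin has a finite certificate. No effective list of further certificates can account for the rest of $F_f$. For $X=\C$, on the other hand, a generic Julia set is computable from $f$, since one can search in parallel for repelling periodic points and for basins.

(b) Moore \cite{Moore1991} simulated Turing machines by piecewise affine maps. He conjectured that universal computation in finite dimension is neither stable under perturbation nor generic \cite{Moore1998}. Analytic examples on compact manifolds are given in \cite{CMP}. The robust examples of \cite{GZ} use unbounded orbits and perturbations that are uniformly small on the whole space. On compact spaces, random noise is known to make long-term statistics computable \cite{BGR}. Theorem \ref{t:main}, applied to a universal algorithm, disproves the conjecture for holomorphic perturbations. Boxes with real centres give a real polynomial example in the plane. We make no claim about merely smooth perturbations.

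(c) The proof constructs an attracting fixed point of renormalisation that can be programmed. Several ideas are borrowed. The tape is stored in two coordinates as in \cite{Moore1991}. A hierarchy in which a machine simulates a more reliable copy of itself is the method of G\'acs \cite{Gacs}; see also \cite{DRS}. Cancelling a systematic error by repeating it in different frames is familiar in quantum control \cite{KV}. Renormalised iterates were used to produce universal dynamics by Turaev \cite{Turaev}. We use no results from these papers.
\end{remark}

In Section \ref{s:proof} we deduce our results from a renormalisation theorem, which is proved in the remaining sections. Section \ref{s:cancel} shows how to cancel errors that repeat themselves exactly. Section \ref{s:compile} builds a system whose errors do repeat themselves. In Section \ref{s:self}, that system is made to simulate itself.

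\section{Proof of the main theorem}\label{s:proof}

\noindent
Put $p_\eta(x)=x/(1+\eta x)$, so that $p_\eta\circ p_{\eta'}=p_{\eta+\eta'}$ and $p_\eta(x)=\eta^{-1}p_1(\eta x)$. Let $S_\eta$ be the finite set of maps, called \emph{letters}, that replace one coordinate $z_j$ of $z\in\C^d$ by
\[ -z_j,\qquad 2^{\pm1}z_j,\qquad z_j\pm1,\qquad z_j\pm z_k\ \ (k\neq j),\qquad\text{or}\qquad p_{\pm\eta}(z_j). \]
We fix a small power $\delta$ of $2$, specified in Section \ref{s:self}.

A \emph{machine} $M$ has finitely many \emph{states}. Each state $p$ has its own copy $\C^d_p$ of $\C^d$, containing finitely many disjoint closed polydiscs, called \emph{pieces}. Each piece $D$ has a target state $q$ and a \emph{gate} $M_D$, which is an injective holomorphic map from a neighbourhood of $D$ to $\C^d_q$. There are two \emph{terminal} states, numbered $0$ and $1$, with no pieces. A set \emph{follows the path} $D_1,\ldots,D_l$ if it lies in $D_1^\circ$, its image under $M_{D_1}$ lies in $D_2^\circ$, and so on.

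Consider a finite flow chart whose instructions are letters of $S_1$, two stop instructions, and \emph{bit tests}. A bit test branches according to whether $|z_j|\leq\delta$ or $|z_j-1|\leq\delta$. Such a flow chart defines an \emph{elementary machine}. A letter has the single piece $\B(3)$, cut down to $|z_j|\leq\frac12$ for the letters $p_{\pm1}(z_j)$. A bit test has the two evident pieces in $\B(3)$, with identity gates. An orbit is \emph{safe} if it keeps a distance at least $\delta/2$ from the boundaries of the pieces and, should it reach a terminal state, does so in $\B(\frac12)$.

\begin{lemma}\label{l:stacks}
Suppose that a Turing machine issues commands to apply letters of $S_1$ and bit tests to a data point $z$, which always stays in $\B(2)$. Then the Turing machine and its data can be simulated together by a finite flow chart. The position stays in $\B(2)$. It is an affine image of the data, and the inverse of this affine map has derivative $2^{O(l)}$, where $l$ is the length of the tape.
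\end{lemma}

\begin{proof}
To push a digit $i\in\{0,1\}$ onto stack $j\in\{1,2\}$, replace the $j$-th coordinate $x$ by $i+\delta x/4$. The result is within $\delta/2$ of $i$, so the digit can be read by a bit test and then popped by the inverse map. Two stacks simulate a tape.

To execute a command, move the tape so that the coordinates involved carry no digits. This is impossible only for $z_j\mapsto z_j\pm z_k$ with $\{j,k\}=\{1,2\}$. In that case, put the tape on stack $j$, together with a record of the height of that stack, and fill stack $k$ to the same height with zeros. Both data coordinates are now scaled by the same factor, so the letter acts correctly on the data and leaves the digits alone. Then use the record to remove the zeros.
\end{proof}

Given a machine $M$, let $\mathcal B$ be the Banach space of tuples $g=(g_D)$ of bounded holomorphic maps $D^\circ\to\C^d$. The following is the key result. It is proved in Sections \ref{s:cancel}--\ref{s:self}.

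\begin{theorem}\label{t:key}
Let $E$ be an elementary machine and let $\kappa>0$. There are a machine $M$, a state $o$ of $M$, and affine isomorphisms $\psi_p:\C^d_p\to\C^d_o$, one for each state $p$, all defined over $\mathbb Q$, with the following properties.
\begin{enumerate}
\item[(a)] The pieces of each state differ in one factor only. The states of $E$ are states of $M$, with the same pieces and the same terminal states. If a piece $D$ has target $q$ in $E$, then $M_D=\psi_q\circ E_D$.
\item[(b)] For every piece $D$ of $M$, in state $p$ and with target $q$, the set $\psi_p(D)$ follows a path $D_1,\ldots,D_l$ with $l\geq 2$. The holomorphic map $\mathcal R_0$ defined near $M$ in $\mathcal B$ by
\[ \mathcal R_0(g)_D=\psi_q^{-1}\circ g_{D_l}\circ\cdots\circ g_{D_1}\circ\psi_p \]
fixes $M$.
\item[(c)] If $p$ is terminal, $\psi_p(\B(1))$ follows a path into $\B(1)^\circ\subset\C^d_p$.
\item[(d)] There are polynomial vector fields $\Xi_pu$, depending on finitely many Taylor coefficients of $u\in\mathcal B$ through rational matrices, such that for all $D$, $p$, $q$ as in {\rm (b)},
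\[ \sup_{D^\circ}\big|d_M\mathcal R_0(u)_D-(\Xi_qu)\circ M_D+dM_D\cdot\Xi_pu\big|\leq\tfrac\kappa2\|u\|. \]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1: an elementary machine.} We make a Turing machine read the digits of its data point $z$. Suppose it knows that $z\in Q_w$, and that the $j$-th factors separate $Q_{w0}$ from $Q_{w1}$. The functions $x+1$ and $p_1(2^{-i}x)$, $i\geq1$, span a dense subspace of the holomorphic functions on the unit disc. By Runge's theorem and the condition on conjugates, some combination $\varphi$ of them with real dyadic coefficients differs by less than $\delta/4$ from $i$ on the $j$-th factor of $Q_{wi}$, for $i=0,1$. Such a $\varphi$ can be found by a search.

Take $k\neq j$. Multiply $z_k$ by $2^{-t}\delta$, add $2^{-t}\varphi(z_j)$ to it term by term, and multiply it by $2^t$. For $t$ large, this can be done with letters of $S_1$ while the data stay in $\B(2)$ and $p_{\pm1}$ is applied only to points of modulus at most $\frac14$. A bit test now reveals the next digit, and the letters are undone.

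Lemma \ref{l:stacks} thus gives an elementary machine $E$ in which the orbit $(x_t)$ of every input $x=x_0$ is safe. It reaches terminal state $i$ exactly when the algorithm halts with output $i$, and is infinite otherwise. (We halve all coordinates twice before stopping.)

Choose $\mu\geq2$ and $\rho>0$, depending only on $E$, as follows. At each step of a safe orbit, the $\rho$-ball about $x_t$ lies in the piece, and the gate is $\mu$-Lipschitz on it. Moreover, every holomorphic map at a sufficiently small distance $\gamma$ from the gate has a $\mu$-Lipschitz inverse branch on the $\rho$-ball about $x_{t+1}$, within $\mu\gamma$ of the inverse of the gate. Apply Theorem \ref{t:key} with $\kappa=\mu^{-3}$.

\emph{Step 2: renormalisation.} Put $\Psi_{p,g}=\psi_p\circ(\id+\Xi_p(g-M))$, and define $\mathcal R(g)$ like $\mathcal R_0(g)$, with $\Psi_{p,g}$, $\Psi_{q,g}$ in place of $\psi_p$, $\psi_q$. By (d), $\|d_M\mathcal R\|\leq\kappa/2$. Hence, for $g$ in a small ball about $M$, the maps $g_t=\mathcal R^t(g)$ are defined for all $t$ and satisfy $\|g_t-M\|\leq\kappa^t\|g-M\|$.

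Write $\Psi_t$ for the maps $\Psi_{p,g_t}$. Through $\Psi_t$, each step of $g_{t+1}$ is carried out by at least two steps of $g_t$. By (a), the maps $E_t=\Psi_t^{-1}\circ g_t$ on the pieces of $E$ satisfy $\|E_t-E\|\leq\gamma\kappa^t$, where $\gamma$ is as small as we wish.

\emph{Step 3: shadowing.} Let $x\in I$. Using the pieces visited by $x$, define
\[ \Phi^t=E_0^{-1}\circ\cdots\circ E_{t-1}^{-1}\circ E^t \]
on the ball $B_t$ of radius $\rho\mu^{-t}/2$ about $x$. This makes sense because, by backward induction, the point obtained at time $s$ is within $2\mu\gamma\kappa^s<\rho/2$ of the $E$-orbit. The difference $\Delta_t=\Phi^{t+1}-\Phi^t$ satisfies
\[ |\Delta_t|\leq\mu^{t+1}\gamma\kappa^t=\gamma\mu^{1-2t}\quad\text{on }B_{t+1}. \]
Put $\Delta_t=0$ once the orbit has terminated, and let $\Phi_g=\id+\sum\Delta_t$. For $x,x'\in I$ we have
\[ |\Delta_t(x)-\Delta_t(x')|\leq C\gamma\mu^{-t}|x-x'|, \]
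with $C$ depending only on $E$. Indeed, if $x'$ lies in the ball concentric with $B_{t+1}$ and of half the radius, then it visits the same pieces up to time $t$, and the Cauchy estimates apply. Otherwise the bound on $|\Delta_t|$ suffices. This proves the Lipschitz claim for small $\gamma$. The rest of (a) holds because each $\Delta_t$ has the stated properties and the series converges at a known rate.

\emph{Step 4: the orbit.} Let $y_0=\Phi_g(x)$ and $y_{t+1}=E_t(y_t)$. The point $y_t$ is close to $x_t$ and lies in the same piece. The $g$-orbit of $y_0$ moves through the pieces of $M$ and reaches $\Psi_0\circ\cdots\circ\Psi_{t-1}(y_t)$ at a time $n_t\geq2^t-1$.

If $x_t$ is in a terminal state, we apply (c), which persists under perturbation, to $g_{t-1},\ldots,g_0$ in turn. We find that the $g$-orbit reaches $\B(1)$ in that terminal state. If $(x_t)$ is infinite, then the inverse of $d_{y_0}g^{n_t}$ has norm $2^{O(t)}$. In a basin of attraction, the derivative would decay exponentially in $n_t$, so $y_0$ lies in no basin.

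\emph{Step 5.} Add the piece $\B(1)$, with gate $z\mapsto z/2$, to each terminal state. Place the states far apart in a single $\C^d$ by integer translations in $z_1$, leaving the initial state of $E$ where it is. The union $K$ of the pieces is polynomially convex by (a). By the Oka-Weil theorem, the gates can be approximated on $K$ by one polynomial map $f_0$, which by symmetry may be taken to have rational coefficients.
\end{proof}

We apply Theorem \ref{t:main} to two algorithms. For the input scheme, start with a box whose factors lie in the upper half-plane. Bisect in the $2d$ real directions in turn, and at step $k\geq1$ shrink each half about its centre by the factor $1-2^{-k}$. The limit Cantor set has positive volume, shared equally among the boxes of each generation.

\smallskip\noindent
\emph{The first algorithm} reads digits until, for some $k\geq2$, the $k$ digits starting in position $k^2$ are all zero. It then outputs $0$. It fails to halt on at least half the volume of the Cantor set, but halts on a dense subset. As $\Phi_g$ is bi-Lipschitz, the boundary of the basin of $s_0$ meets $K$ in a set of positive volume.

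\smallskip\noindent
\emph{The second algorithm} reads a word $w=1^k0$ and runs the $k$-th Turing machine. If that halts, it reads one more digit and outputs it. Let $x_0$, $x_1$ be the centres of $Q_{w0}$, $Q_{w1}$. If the machine halts, $\Phi_g(x_0)$ and $\Phi_g(x_1)$ lie in different basins. If it does not, then $Q_w\subset I$, and both points lie in $\Phi_g(Q_w^\circ)$. This set is connected and open, and its orbit stays in $K$, so it is contained in the Fatou set. It meets no basin.

Now suppose that $g$ is globally defined and that we have a picture of $J_g$. The $k$-th machine runs forever if and only if the two points are joined by a chain of balls marked $0$. We can search for such a chain while running the machine. Hence $g$ and the picture together solve the halting problem.

\begin{proof}[Proof of Theorem \ref{t:generic}]
(b) Let $f\in\End X$, let $Y\subset X$ be compact and holomorphically convex, and let $p\notin Y$. Since $X$ is Oka, there is a holomorphic map $\pi:\C^d\to X$ taking a neighbourhood of $0$ biholomorphically onto a neighbourhood of $p$. Choose a small holomorphically convex compact neighbourhood $Y'\sqcup W$ of $Y\cup\{p\}$. After precomposing $\pi$ with a contraction, we may assume that it embeds a polydisc containing $K\cup f_0(K)$ in its interior into $W^\circ$.

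The map equal to $f$ near $Y'$ and to $\pi\circ f_0\circ\pi^{-1}$ near $W$ extends continuously to $X$. By the Oka property \cite[Section 5.4]{Forstneric}, it can be approximated on $Y'\cup W$ by endomorphisms. Theorem \ref{t:main} applies to these and to their neighbours. It therefore applies on a dense open subset of $\End X$. There are only countably many algorithms and schemes, and the second algorithm gives the last claim of (b).

(a) For $U$ in a countable basis of $X$, let $\mathcal S_U$ be the interior of the set of endomorphisms whose Julia set meets $U$ in positive volume. A generic $f$ lies in no $\partial\mathcal S_U$. It is thus enough to show that $f\in\overline{\mathcal S_U}$ if $U\not\subset\rne(f)$.

Let $Y$ be as above. As in the proof of the closing lemma in \cite[Section 2]{AL}, after a small perturbation there is $q\in U$ whose orbit first leaves $Y$ at a point $p=f^k(q)$, with $d_qf^k$ invertible. Choose $Y'$ as in the proof of (b). Then choose $W$ so small that $f^k$ has an inverse branch from a neighbourhood of $W$ into $U$, with intermediate images in the interior of $Y'$. Insert the first algorithm in $W$. The inverse branch persists and takes a basin boundary of positive volume into $U$. Basin boundaries lie in the Julia set.

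(c) We may take $\pi$ to be affine and rational. The second algorithm then shows that $f$ and a picture of $J_f$ solve the halting problem. A generic $f$ does not solve it alone. Otherwise a single Turing machine would do so for a set of maps dense in some open set. We could then solve the halting problem by searching for a rational polynomial map in that open set, and finitely many strict approximations of it, on which the machine gives an answer.

Conversely, for a rational open ball $U$, the set $\mathcal T_U$ of maps with a repelling periodic point in $U$ is a computably enumerable union of basic open sets. With the halting problem we can decide whether a basic open set meets $\mathcal T_U$. A generic $f$ lies in no $\partial\mathcal T_U$, so we can decide whether $f\in\mathcal T_U$. By \cite[Theorem 1(c)]{AL}, this tells us whether $U$ meets $J_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:projective}]
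Let the first digit select one of the two algorithms. For $k>\deg f_0$ and small $t\neq0$, the map $f_0+t(z_1^k,\ldots,z_d^k)$ extends to $\mathbb P^d$, and Theorem \ref{t:main} applies to all nearby maps. Algebraic numbers are computable. By a theorem of Sacks \cite[Section 8.12]{DH}, the binary sequences that compute a given non-computable set form a null set.
\end{proof}

\section{Cancelling errors}\label{s:cancel}

\noindent
Fix a large integer $m$, let $n\to\infty$, and put
\[ \eta=2^{-n},\qquad h=\eta^m. \]
A \emph{constant} is independent of $n$, but may depend on $m$ and $E$. An \emph{absolute} constant depends only on $d$. A quantity is \emph{moderate} if it is $O(h^{-C})$ and \emph{negligible} if it is $O(h^{m-C})$, where $C$ is absolute. We write $\approx$ for equality up to a negligible term. The point is that no exponent $C$ depends on $m$, so at the end we can choose $m$ to make all negligible terms tend to $0$. A set depending on $n$ is \emph{bounded} if it lies in $\B(O(1))$ and \emph{small} if it lies in $\B(O(h))$.

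A vector field $u$ is \emph{admissible} if it is holomorphic and moderate on $\B(c/\eta)$ for some constant $c>0$. Let $[u]\in\mathcal P$ and $[u]_m\in\mathcal J$ be its Taylor polynomials at $0$ of degrees $m^2$ and $m$, where $\mathcal P$ and $\mathcal J$ denote the corresponding spaces of polynomial fields. The Cauchy estimates give
\[ u\approx[u]\ \text{ on bounded sets},\qquad u\approx[u]_m\ \text{ on small sets}. \]

A word $w=s_l\cdots s_1$ in $S_\eta$ has the partial products $\theta_k=s_k\circ\cdots\circ s_1$. It is \emph{closed} if $\theta_l=\id$. It is \emph{wide} if $l$ is moderate and, on some $\B(c/\eta)$, the maps $\theta_k$ are holomorphic, $|\theta_k(z)|=O(1+|z|)$, and $(d\theta_k)^{-1}$ is moderate, uniformly in $k$.

Suppose that each letter $s$ is perturbed to $s\circ(\id+tv_s)$, where the \emph{error} $v_s$ is admissible. To first order in $t$, the word $w$ becomes $w\circ(\id+tv_w)$, where
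\[ v_w=\sum_{k=1}^l\theta_{k-1}^*v_{s_k},\qquad \theta^*u=(d\theta)^{-1}\,u\circ\theta. \]
Thus $v_{w'w}=w^*v_{w'}+v_w$, and the error of a wide word is admissible. We also allow extra letters that act as the identity but have errors of their own. All the words constructed below are independent of the errors.

\begin{lemma}\label{l:translation}
If $n\leq k=O(n)$, translation by $\pm2^{-k}e_j$ is a wide word of length $O(n)$ whose partial products satisfy $|\theta(z)|\leq(1+o(1))(1+|z|)$. Hence translation by a bounded real dyadic vector with denominator $2^{O(n)}$ is a wide word.
\end{lemma}

\begin{proof}
For $n\leq i\leq2n$, the shear $z_j\mapsto z_j+2^{-i}z_l$ is obtained by halving $z_l$ repeatedly, adding it to $z_j$, and restoring it. The commutator of this shear with translation by $te_l$ is translation by $\pm2^{-i}te_j$. Starting from a unit translation, a bounded number of such steps reaches $2^{-k}$. Each completed shear is $\id+O(\eta)$, so the stated bound holds and the inverse derivatives remain $O(\eta^{-2})$.
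\end{proof}

The next lemma says that every linear operation on errors is a sum of pull-backs. No minus signs are needed.

\begin{lemma}\label{l:sum}
Let $L:\mathcal P\to\mathcal J$ be linear, with real coefficients and moderate norm. There are moderately many wide words $g_i$ such that $\sum g_i^*u\approx L[u]$ on small sets, for every admissible $u$.
\end{lemma}

\begin{proof}
Let $\theta$ range over the words in $S_1$ without translations, viewed as germs at $0$. We claim that the jets at $0$, of any fixed order, of the fields $\theta^*\partial_l$ span all jets of that order. For $\alpha,\beta\in\Z$ and $\theta(z)=(p_\alpha(z_1)+p_\beta(z_2),z_2,\ldots,z_d)$,
\[ \theta^*\partial_2=\partial_2-(1+\alpha z_1)^2(1+\beta z_2)^{-2}\partial_1. \]
The jet of this field is polynomial in $\alpha,\beta$, so the span contains $z_2^k\partial_1$ and $z_1z_2^k\partial_1$ for $k\geq0$. The span is invariant under $SL_d(\Z)$, hence under its Zariski closure $SL_d(\C)$. By the lemma of Anders\'en and Lempert \cite{AnL}, \cite[Section 4.10]{Forstneric}, the linear transforms of these fields span all polynomial fields. This proves the claim.

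For $a\in\Z^d$ and small $t\in\mathbb R$, $b\in\mathbb R^d$, define $G_{a,\theta}(t,b):\mathcal P\to\mathcal J$ by
\[ G_{a,\theta}(t,b)u=\big[\,y\mapsto d\theta(y+b)^{-1}\,u\big(a+t\theta(y+b)\big)\,\big]_m. \]
Its derivative in $b_i$ at $(0,0)$ sends $u$ to $[\partial_{y_i}\theta^*(u(a))]_m$, where $u(a)$ is viewed as a constant field. These derivatives span the real linear maps $\mathcal P\to\mathcal J$. Indeed, evaluations at integer points span the dual of $\mathcal P$; we may compose $\theta$ with elements of $SL_d(\Z)$, which span all matrices; and we have the claim for jets of order $m+1$.

Choose finitely many pairs $(a_i,\theta_i)$ whose derivatives span, and include $(a,-\theta)$ along with each $(a,\theta)$. The sum $G(t,b)=\sum_iG_{a_i,\theta_i}(t,b^i)$ is independent of $n$ and vanishes at $(0,0)$, where its derivative in $b=(b^i)$ is surjective.

Put $L'u(y)=h\eta\,(Lu)(y/\eta)$. This operator is moderate, since $\eta^{-m}=h^{-1}$. Choose a moderate positive integer $\nu\geq\|L'\|/h$. By the implicit function theorem, $G(h,b)=L'/\nu$ has a solution $b=O(h)$. Round its entries to multiples of $h^m$, and put
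\[ g_i(z)=a_i+h\,\theta_i(\eta z+b^i). \]
This is a wide word: translate by $b^i/\eta$, apply $\theta_i$ with $p_{\pm1}$ replaced by $p_{\pm\eta}$, multiply by $h\eta$, and translate by $a_i$. For $u\in\mathcal P$,
\[ [g_i^*u]_m(z)=(h\eta)^{-1}\big(G_{a_i,\theta_i}(h,b^i)u\big)(\eta z). \]
Now take each $g_i$ exactly $\nu$ times.
\end{proof}

\begin{lemma}\label{l:closed}
Let $r$ be a closed wide word and let $L$ be as in Lemma \ref{l:sum}. There are closed wide words $\bar r$ and $r_L$ with $v_{\bar r}\approx-v_r$ and $v_{r_L}\approx L[v_r]$ on small sets.
\end{lemma}

\begin{proof}
Let $\mathcal C_L(r)=\prod g_i^{-1}rg_i$, and let $1$ be the empty word. On small sets,
\[ v_{\mathcal C_L(r)}=v_{\mathcal C_L(1)}+\sum g_i^*v_r\approx v_{\mathcal C_L(1)}+L[v_r]. \]
Write $\mathcal C$ for $\mathcal C_L$ when $Lu=-[u]_m$. Then $\bar r=\mathcal C(r\,\mathcal C(1))$ and $r_L=\mathcal C_L(r)\,\overline{\mathcal C_L(1)}$ have the required errors.
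\end{proof}

Errors of the form $s^*\xi-\xi$ come from a change of coordinates, and closed words cannot detect them. We remove them by normalising. Write $Z$ for the word $2\id$, $T_j$ for translation by $e_j$, and $P_j$ for the letter $p_\eta(z_j)$. Call a letter \emph{free} if it commutes with all translations in $z_1$. We use two normalisations.
\begin{enumerate}
\item[(N1)] $[v_Z]$ is linear, and $v_{T_j}(0)=0$ for all $j$.
\item[(N2)] $v_s=0$ for all free $s$, and $v_Z(0)$ has first component $0$.
\end{enumerate}
Any errors can be made to satisfy (N1) by subtracting $s^*\xi-\xi$, with $\xi\in\mathcal P$ admissible and linear in $v$. Indeed, $Z^*$ multiplies homogeneous fields of degree $k$ by $2^{k-1}$, which determines the parts of $\xi$ of degree $k\neq1$. The equations $\xi(e_j)-\xi(0)=v_{T_j}(0)$ then determine the linear part. Errors that vanish on the free letters can be made to satisfy (N2) with $\xi$ a constant multiple of $\partial_1$.

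We also need a version with two copies of the alphabet $S_\eta$, each with its own normalised errors. They are joined by letters $\mathsf e$ and $\mathsf e^{-1}$, which act as the identity, have arbitrary admissible errors, and lead from the first alphabet to the second and back.

\begin{proposition}\label{p:correct}
Fix one of the two normalisations, with one or two alphabets. For every wide word $w$ there is a wide word $\hat w$, defining the same map, such that $v_{\hat w}\approx0$ on small sets for all normalised errors.
\end{proposition}

\begin{proof}
We first show that the errors of the letters can be recovered from those of boundedly many closed words. Take the closed words $r$ that express the following relations, in each alphabet:
\begin{itemize}
\item $s^{-1}s=1$ for every letter $s$, and $ZT_j=T_j^2Z$;
\item $sZ=Zs$ and $sT_j=T_{se_j}s$, for $s$ linear or $s=\mathsf e$, where $T_{se_j}$ is written in terms of $T_1,\ldots,T_d$;
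\item $P_jZ=ZP_j^2$, and $P_j$ commutes with translating and with doubling any other coordinate.
\end{itemize}
We also use the identity $2p_1(x+1)-1=p_1(x/2)$ in the $j$-th coordinate, with $p_1$ written as $P_j^{1/\eta}$. Conjugating it by $z\mapsto\eta z$ gives a closed wide word $\rho_j$. Closed words in the second alphabet are conjugated by $\mathsf e$.

On the fixed finite-dimensional space of normalised errors with all $v_s\in\mathcal P$, consider the linear maps
\[ v\mapsto\big(([v_r])_r,\ (\eta^2v_{\rho_j}(0))_j\big). \]
They are bounded uniformly in $n$. We claim that they are uniformly bounded below. If not, some sequence of unit vectors has images tending to $0$ as $n\to\infty$. A limit $v$ satisfies $v_r=0$ for all $r$, with $P_j$ now acting as the identity, and $\eta^2v_{\rho_j}(0)\to0$ along a subsequence.

The relation $ZT_j=T_j^2Z$ gives
\[ T_j^*v_Z-v_Z=Z^*(v_{T_j}+T_j^*v_{T_j})-v_{T_j}. \]
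Under (N1), the left side is constant. If $v_{T_j}$ had degree $k\geq1$, its leading term would appear on the right multiplied by $2^k-1$. So $v_{T_j}$ is constant, hence $0$, and then the linear field $v_Z$ is $0$. Under (N2), $v_{T_j}=0$, so $v_Z$ is constant. As $Z$ commutes with doubling $z_k$, $k\neq1$, the field $v_Z$ is a multiple of $\partial_1$, hence $0$.

In both cases, the second group of relations now shows that $v_s$ is constant and $Z$-invariant, hence $0$, for $s$ linear or $s=\mathsf e$. The third group shows that $v_{P_j}=\gamma_jz_j^2\partial_j$ for some $\gamma_j\in\C$. This error changes $p_\eta$ to $p_{\eta-t\gamma_j}$, and so changes $p_1$ to $p_b$ with $b=1-t\gamma_j/\eta$. Since $2p_b(1)-1$ has derivative $-\frac12$ at $b=1$, we get $\eta^2v_{\rho_j}(0)=\gamma_je_j$. Thus $\gamma_j=0$ and $v=0$, a contradiction.

Our maps therefore have uniformly bounded real left inverses. For normalised admissible errors, replacing each $v_s$ by $[v_s]$ changes the error of a wide word negligibly on bounded sets. Hence
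\[ [v_w]_m\approx-\sum_rL_r[v_r], \]
where the sum now includes the words $\rho_j$, and the $L_r$ are real and moderate. Take $\hat w=w\prod_rr_{L_r}$.
\end{proof}

In particular, for each letter $s$ there is a word $W_s$ of moderate length that defines the map $x\mapsto h\,s(x/h)$ and has negligible error on small sets when the errors are normalised. If $s$ is linear, take $\hat s$. If $s=T_j^{\pm1}$, correct translation by $\pm he_j$. If $s=P_j^{\pm1}$, take $\hat s^{1/h}$.

\section{Compiling a program}\label{s:compile}

\noindent
In Section \ref{s:cancel}, a letter had the same error each time it was used. In a machine, different pieces have unrelated errors. We bridge this gap with a machine in two parts, each of which cancels the errors of the other.

Let $N=h^{-C_2}$, where $C_2$ is a large absolute integer, let $\tau=h^2/N$, and let $\chi:\{0,\ldots,N\}\to\{0,1\}$ be any function. A \emph{program} is a finite flow chart whose instructions are letters of $S_\eta$, two stop instructions, and \emph{queries}. A query applies when $|z_2-j/N|\leq\tau$ for some $j$. It leaves $z$ unchanged and branches according to $\chi(j)$. One vertex, carrying a letter, is the \emph{origin}. A \emph{run} on a set $U$ is a path of moderate length, starting at the origin and taken by all points of $U$, whose partial products are bounded on $U$ and have moderate inverse derivatives there.

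\begin{proposition}\label{p:compile}
For every program with at most $1/h$ vertices, there are a machine $M$, a state $o$, and a dyadic number $a_*$ such that the following hold, with $\iota(z)=h^2z+a_*e_1\in\C^d_o$.
\begin{enumerate}
\item[(a)] If a run on $U$ ends at a stop instruction, then $\iota(U)$ follows a path into $\B(1)^\circ$ in the corresponding terminal state. If it ends at the origin and defines the map $\theta$, then $\iota(U)$ follows a path defining $\iota\circ\theta\circ\iota^{-1}$.
\item[(b)] Give the gates arbitrary moderate holomorphic errors. In the coordinate $z$, the error of the latter path is $\approx\theta^*\Xi-\Xi$ on $U$. The field $\Xi$ is holomorphic on $\B(1/h)$ and independent of the run. It depends linearly and continuously on the restrictions of the errors to compact subsets of the interiors of the pieces, and is real if they are.
\item[(c)] There is an absolute $C_1$, independent of $C_2$, such that $M$ has at most $h^{-C_1}$ states, and its pieces and their images lie in $\B(h^{-C_1})$. The pieces of a state are translates of one another in one real coordinate direction, and the ratio of their spacing to their radius in that direction tends to infinity. The radii are powers of $2$, at least $N^{-2}$.
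\item[(d)] Each gate is the identity or a letter of $S_1$, composed on both sides with diagonal affine maps whose multipliers are powers of $2$ between $N^{-2}$ and $N^2$. Here $p_{\pm1}$ is applied only to points of modulus at most $\frac12$. All coefficients and centres are real dyadic numbers with $O(n)$ digits.
\item[(e)] Each state has at most $h^{-C_1}$ pieces, except for the \emph{query states}. These have $N+1$ pieces, centred at the points $h^2je_2/N$. Their gates are conjugate by the corresponding translations, and their targets depend only on $\chi(j)$. Nothing else depends on $\chi$.
\end{enumerate}
\end{proposition}

The program will be spread over many \emph{lines}, each with a real address. The next lemma makes the addresses invisible to the errors.

\begin{lemma}\label{l:address}
Let $\nu\geq1/h$ be a moderate power of $2$, and let $\Lambda=\nu^2/h^2$. Consider at most $\nu$ groups of lines. Each group has one of boundedly many \emph{roles}, which determines its size, $m$ or $m+1$. The groups are disjoint, except that a group may share one line with one group of another role. Then the lines can be given addresses in $h^m\Z$, of size $O(h\Lambda)$ and at least $c/h$ apart, with the following property. If $\varphi$ is holomorphic and bounded by $1$ on $|a|\leq\Lambda/2$, then the sum of $\varphi$ over the addresses of a group depends only on its role, up to $O(h^m)$.
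\end{lemma}

\begin{proof}
For each role, choose a real polynomial $\pi$, of degree equal to the group size, with simple real roots. Let $0$ be a root of each of them, and let no two have another root in common. Mark one line in each group, the shared line if there is one, and number the marked lines $1,2,\ldots$

Give the group with marked line $i$ the solutions of $\pi(x)=\pi(i/\nu^2)$, the marked line receiving $i/\nu^2$. For large $n$, all these points are real and at least $c/\nu^2$ apart. By Newton's identities, their power sums of degree less than $m$ depend only on the role. Multiply by $\nu^2/h$, round, and apply Taylor's formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:compile}]
\emph{Step 1: correcting the program.} Use the coordinate $y=hz$, and replace each letter $s$ by the word $W_s$ for (N1).

Near the $j$-th query location, use the local coordinates $u_2=(y_2-hj/N)/\tau$ and $u_k=y_k$ for $k\neq2$. Admit as new instructions, called \emph{local letters}, the free letters in the coordinates $u$ that involve $u_2$. A local letter acts in this way near every query location. Every other letter in the coordinates $u$ is an ordinary letter, except $u_2\mapsto u_2\pm u_1$, which is a wide word of length $O(n)$ in ordinary letters.

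Regard a query with outcome $i$ as an identity letter $\mathsf q_i$. Follow it by the word $\overline{\mathsf q_i}$ of Lemma \ref{l:closed}, formed in the coordinates $u$; the query is made on a small set in these coordinates. We may assume that no vertex has more than two incoming edges. Where there are two, insert on the $i$-th of them the word $\overline{\mathsf j_i}$ followed by $\mathsf j_i$, where $\mathsf j_0$, $\mathsf j_1$ are new identity letters. Call $\mathsf q_0,\mathsf q_1,\mathsf j_0,\mathsf j_1$ \emph{marks}. Section \ref{s:cancel} gives the following.
\begin{enumerate}
\item[($*$)] Suppose that each instruction has an admissible error, the same wherever it occurs. For local letters and the $\mathsf q_i$, this is meant in the coordinates $u$, separately for each $j$. Then the error of a run is $\approx\theta^*\xi-\xi$, with $\xi$ independent of the run.
\end{enumerate}

\emph{Step 2: lines.} Replace each ordinary or local letter $s$ by a block of $2m+1$ lines carrying $s,s^{-1},\ldots,s$. Give each stop instruction a block of the same size, and each mark a block of $2m$ lines. The odd lines of a $\mathsf q_i$-block carry the query, and all other lines of the blocks of marks are idle. At a branching, the two $\mathsf q_i$-blocks share their first line. Where two edges meet, the two $\mathsf j_i$-blocks share their last line.

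Moves from one line to the next have five \emph{kinds}. In the block of a mark, a move from an odd to an even line has that mark as its kind. All other moves are plain. A line has at most one incoming and one outgoing move of each kind.

The odd lines of a block form a group, and so do the even lines. The role of a group consists of the instruction and the parity. Assign addresses by Lemma \ref{l:address}, and let $a_*$ be the address of the first line belonging to the origin.

\emph{Step 3: the machine.} On the line with address $a$, the position of the machine is $x+ae_1$, where $x=hy$. Put $R=1/(4\eta)$. In all pieces, the coordinates $z_k$, $k\geq3$, range over $|z_k|\leq R$. The machine consists of a \emph{memory} and a \emph{driver}.

The memory has one state for each of the following \emph{requests}: apply a given letter that is not free; read the line; move forward, or backward, along a move of a given kind. For each address $a$ at which the request makes sense, the state has the piece
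\[ |z_1-a|\leq R,\qquad|z_2|\leq\Lambda. \]
The gate sends $x+ae_1$ to $s(x)+ae_1$, to itself, or to $x+a'e_1$, respectively, where $a'$ is the new address. All these gates commute with translations in $z_2$. The target is a \emph{return state}, of which there is one for each possible reply. The reply to a read request is the instruction on the line and, unless this is a query, the kind of the outgoing move. Other replies are empty.

The driver repeats the following cycle, starting in the state $o$.
\begin{enumerate}
\item[(i)] It performs $\bar{\mathsf r}$ and then $\mathsf r$, where the identity letter $\mathsf r$ is the read request, and branches on the last reply.
\item[(ii)] It executes the instruction. For an ordinary letter $s$, it performs the word $W_s$ for (N2). For a local letter or a query, it uses one query state, with the pieces $|z_1|\leq\Lambda$, $|z_2-h^2j/N|\leq h\tau R$. For a stop instruction, it applies $z\mapsto z/(2\Lambda)$ and enters the terminal state.
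\item[(iii)] It performs the word $\hat{\mathsf e}$ for (N2), where $\mathsf e^{\pm1}$ are the forward and backward requests of the appropriate kind. There is just one copy of this routine for each kind.
\end{enumerate}
The driver applies the free letters in these words itself, on pieces $|z_1|\leq\Lambda$, $|z_2|\leq R$. Every other letter $s$ is a request, and is expanded into $2m+1$ requests $s,s^{-1},\ldots,s$, with $\mathsf r^{-1}=\mathsf r$. Each of these gets its own \emph{return address} $b$ from Lemma \ref{l:address}. The odd and the even requests of an expansion form the groups, and parity is the role. We use the same $\nu$ as in Step 2.

To make a request, the driver adds $be_2$ and enters the memory. Each return state has, for each $b$, the piece $|z_1|\leq\Lambda$, $|z_2-b|\leq R$, whose gate subtracts $be_2$ and resumes the routine. The return states count as part of the driver.

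During a run, $x$ stays bounded, and so do the local coordinates whenever they are used. This proves (a). Parts (c)--(e) can be read off from the construction, for $C_2$ large. Note that $N$ affects the lengths of words only by a factor $O(n)$, so $C_1$ is independent of $C_2$. By linearity, we may prove (b) separately for errors in the memory and errors in the driver.

\emph{Step 4: errors in the memory.} The expansion of a request $s$ at address $a$ has the error
\[ \sum_{b\text{ odd}}v_D(x+ae_1+be_2)+s^*\sum_{b\text{ even}}v_{D'}(x+a'e_1+be_2). \]
The sums run over the return addresses of the odd and of the even requests. The pieces $D$, $D'$ and the address $a'$ depend only on $s$ and $a$. By Lemma \ref{l:address}, this field is, up to a negligible term, the same at every place where the driver requests $s$.

We are thus in the setting of Section \ref{s:cancel}, with one alphabet for each address $a$ and no errors on the free letters. Let $\xi_a\in\C\partial_1$ normalise the errors at $a$. Up to negligible terms, (i) has no error, (ii) has the error $W_s^*\xi_a-\xi_a$, and (iii) has the error $\xi_{a'}-\xi_a$. Local letters and queries have no error and preserve $\xi_a$. The sum over a run telescopes to $\theta^*\xi_{a_*}-\xi_{a_*}$.

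\emph{Step 5: errors in the driver.} Charge each step of the driver to the line whose address is current. Thus the steps of (iii) are divided between two lines. The steps charged to a line, and their partial products in the coordinate $x$, are determined by its instruction and the kinds of its incoming and outgoing moves (and by $j$, for a local letter or a query). They are therefore determined by its role.

All driver pieces have radius $\Lambda$ in $z_1$, and the gates in question commute with translations in $z_1$. Hence the error charged to the line with address $a$ has the form $V(y,a)$, where $V$ depends only on the role. It is holomorphic for $|a|\leq\Lambda/2$ and admissible in $y$, or in $u$ where appropriate.

The lines of a group are all entered with the same value of $y$. By Lemma \ref{l:address}, the error of a block therefore depends only on its instruction, up to a negligible term. Now ($*$) applies. It remains to note that a run omits the arrival at $a_*$ at its beginning and includes it at its end. If $\xi'$ is the error charged for this arrival, the discrepancy is $\theta^*\xi'-\xi'$.

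This proves (b), with $\Xi$ the sum of $\xi_{a_*}$, $\xi$, and $\xi'$, written in the coordinate $z$.
\end{proof}

\section{A machine that simulates itself}\label{s:self}

\noindent
We now write a program that can simulate the machine produced from it by Proposition \ref{p:compile}. The program is much smaller than the machine, so it looks up a description of the machine in $\chi$. We reserve the values $\chi(0)=0$ and $\chi(N)=1$.

First we reduce bit tests, whose tolerance is $\delta$, to queries, whose tolerance is only $\tau$. The function
\[ \varphi(y)=10p_1(y)-8p_3(y)-2y \]
fixes $0$ and $1$ and has derivative zero at both points. The map
\[ H(z_1,z_2)=\big(\tfrac12(z_2-w),\,w\big),\qquad w=\tfrac12z_1+\varphi(z_2), \]
is a word in $S_1$. It fixes $(0,0)$ and $(0,1)$, and its derivative there has norm $\frac34$. We choose $\delta\leq\frac1{16}$ so that $H$ contracts the $\delta$-polydiscs about these points by a factor $\frac78$.

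To make a bit test, bring the tested coordinate into second place, multiply $z_1$ by $\delta/2$, apply $H$ a suitable number $O(\log N)$ of times, and query. Then undo these steps in each branch. Since $p_{\pm1}=p_{\pm\eta}^{1/\eta}$, the flow charts of Lemma \ref{l:stacks} become programs. Their partial products stay bounded as long as $p_{\pm1}$ is applied only where $\operatorname{Re}(\pm z_j)\geq-\frac12$.

A Turing machine can also read $\chi(j)$, $j<N$, at any time. It multiplies the data coordinate $z_2$ by $h^2/2$ and applies $z_2\mapsto(z_2+i)/2$ for the $\log_2N$ binary digits $i$ of $j$, lowest first. Now $|z_2-j/N|\leq\tau$. It empties stack 2, queries, and undoes these steps.

\begin{proof}[Proof of Theorem \ref{t:key}]
Take $C_2>2C_1+1$ large enough for Proposition \ref{p:compile}, and put $\lambda=N^{-10}$. We consider machines as in parts (c)--(e) of that proposition, enlarged by the states of $E$. A point $z\in\C^d_p$ with $|z|\leq N$ is represented by the data point $\lambda z$, with the name of $p$, of $\log_2N$ digits, on the tape.

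\emph{Words for the gates.} Every gate, conjugated by $\lambda$, is a word in $S_1$ of length polynomial in $n$. The translations are supplied by Lemma \ref{l:translation}, whose words contain only affine letters. For $p_{\pm1}$, we bring the coordinate to unit scale, apply the letter, and scale back. On the whole piece, the data stay in $\B(2)$ and the inverse derivatives of the partial products are moderate.

\emph{Words for finding the piece.} In a test state of $E$, we rescale the coordinate and make a bit test. In the other states, we try the pieces from left to right. After an affine change, the relevant data coordinate is $\lambda x$, where $|x|\leq N^4$, with $|x|\leq\delta/2$ on the current piece and $\operatorname{Re}x\geq2/\delta$ on all later pieces. Applying $2p_1$ exactly $\log_2(1/\lambda)$ times turns $\lambda x$ into
\[ \frac{x}{1+(1-\lambda)x}. \]
This is within $\delta$ of $0$ on the current piece and within $\delta$ of $1$ on the later ones. The intermediate values have modulus at most $2$, and the inverse derivatives are moderate. We make a bit test and apply the inverse word.

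\emph{The interpreter.} Consider a Turing machine that repeats the following cycle, reading the necessary words from a table stored in $\chi$. If the state named on its tape is terminal, it stops with the corresponding output. Otherwise it finds the piece, applies the gate, and replaces the name on the tape by that of the target.

For a query state, the table lists only the words for $j=0$, the word for the translation between adjacent pieces, and the two possible targets. The Turing machine runs through the values of $j$ with a counter, and reads $\chi(j)$ to choose the target.

It needs only an absolute number of counters of size at most $N$. Its tape therefore has length at most $C\log N$, with $C$ absolute, and a cycle takes a moderate number of steps. The number of its internal states is polynomial in $n$. By Lemma \ref{l:stacks} and the discussion above, it becomes a program with $n^{O(1)}/\eta\leq1/h$ vertices, independent of the table. Put the origin at the start of the cycle.

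Let $\sigma_p$ be the affine map that pushes the name of $p$. For each piece $D$ of state $p$, a cycle is a run on $\sigma_p(\lambda D)$. Indeed, at any moment the partial product is composed of an absolute number of maps of the types just described, each with moderate inverse derivative.

\emph{The fixed point.} Compile this program by Proposition \ref{p:compile}, and put
\[ \psi_p(z)=\iota(\sigma_p(\lambda z)). \]
Add the states of $E$, with the gates $\psi_q\circ E_D$, to obtain $M$. These gates are also given by words as above, since $\psi_q$ is a diagonal affine contraction with dyadic coefficients whose multipliers are powers of $2$ with moderate inverses.

The table of $M$ has at most $h^{-2C_1}n^{O(1)}<N-1$ digits. By Proposition \ref{p:compile}(e), it does not depend on $\chi$. We may therefore define $\chi(1),\chi(2),\ldots$ to be this table, followed by zeros. Parts (a)--(c) of the theorem now hold.

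Finally, let $u\in\mathcal B$ have norm $1$. The perturbation $M+tu$ gives the gates the moderate errors $(dM_D)^{-1}u_D$. The pieces of $E$ do not occur in the paths that define $\mathcal R_0$. Let $\Xi_pu$ be the pull-back of the field $\Xi$ of Proposition \ref{p:compile}(b) by $z\mapsto\sigma_p(\lambda z)$. It is holomorphic near $\B(N)$, and
\[ d_M\mathcal R_0(u)_D\approx(\Xi_qu)\circ M_D-dM_D\cdot\Xi_pu\quad\text{on }D. \]
The difference is $O(h^{m-C})$ with $C$ absolute. Choose $m>C$, and then $n$ so large that the difference is at most $\kappa/4$. Since $\Xi_pu$ depends continuously on the restriction of $u$ to compact subsets of the interiors of the pieces, truncating the Taylor series of $u$ and of $\Xi_pu$ and rounding the resulting real matrices changes $\Xi_p$ as little as we wish. This proves (d).
\end{proof}

\begin{thebibliography}{88}

\bibitem{AnL}
E. Anders\'en, L. Lempert. \textit{On the group of holomorphic automorphisms of $\C^n$.} Invent. Math. \textbf{110} (1992) 371--388.

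\bibitem{AL}
L. Arosio, F. L\'arusson. \textit{Dynamics of generic endomorphisms of Oka-Stein manifolds.} Math. Z. \textbf{300} (2022) 2467--2484.

\bibitem{ABDPR}
M. Astorg, X. Buff, R. Dujardin, H. Peters, J. Raissy. \textit{A two-dimensional polynomial mapping with a wandering Fatou component.} Ann. of Math. \textbf{184} (2016) 263--313.

\bibitem{AvL}
A. Avila, M. Lyubich. \textit{Lebesgue measure of Feigenbaum Julia sets.} Ann. of Math. \textbf{195} (2022) 1--88.

\bibitem{BB}
P. Berger, S. Biebler. \textit{Emergence of wandering stable components.} J. Amer. Math. Soc. \textbf{36} (2023) 397--482.

\bibitem{BGR}
M. Braverman, A. Grigo, C. Rojas. \textit{Noise vs computational intractability in dynamics.} Innovations in Theoretical Computer Science. ACM, 2012.

\bibitem{BY}
M. Braverman, M. Yampolsky. \textit{Non-computable Julia sets.} J. Amer. Math. Soc. \textbf{19} (2006) 551--578.

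\bibitem{BC}
X. Buff, A. Ch\'eritat. \textit{Quadratic Julia sets with positive area.} Ann. of Math. \textbf{176} (2012) 673--746.

\bibitem{CMP}
R. Cardona, E. Miranda, D. Peralta-Salas. \textit{Turing universality of the incompressible Euler equations and a conjecture of Moore.} Int. Math. Res. Not. IMRN (2022) 18092--18109.

\bibitem{DH}
R. G. Downey, D. R. Hirschfeldt. \textit{Algorithmic randomness and complexity.} Springer, 2010.

\bibitem{DPU}
K. Drach, L. Pardo-Sim\'on, B. U\v cakar. \textit{Bounded-orbit wandering domains do not exist.} Preprint, 2026, arXiv:2609.30103.

\bibitem{DRS}
B. Durand, A. Romashchenko, A. Shen. \textit{Fixed-point tile sets and their applications.} J. Comput. System Sci. \textbf{78} (2012) 731--764.

\bibitem{Forstneric}
F. Forstneri\v c. \textit{Stein manifolds and holomorphic mappings.} Second edition. Springer, 2017.

\bibitem{Gacs}
P. G\'acs. \textit{Reliable cellular automata with self-organization.} J. Stat. Phys. \textbf{103} (2001) 45--267.

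\bibitem{GZ}
D. S. Gra\c ca, N. Zhong. \textit{Robust non-computability of dynamical systems and computability of robust dynamical systems.} Log. Methods Comput. Sci. \textbf{20} (2024).

\bibitem{KV}
K. Khodjasteh, L. Viola. \textit{Dynamically error-corrected gates for universal quantum computation.} Phys. Rev. Lett. \textbf{102} (2009) 080501.

\bibitem{Moore1991}
C. Moore. \textit{Generalized shifts: unpredictability and undecidability in dynamical systems.} Nonlinearity \textbf{4} (1991) 199--230.

\bibitem{Moore1998}
C. Moore. \textit{Finite-dimensional analog computers: flows, maps, and recurrent neural networks.} Unconventional models of computation, 59--71. Springer, 1998.

\bibitem{PRW}
N. Prochorov, L. Rempe, J. Waterman. \textit{Absence of bounded-orbit wandering domains.} Preprint, 2026, arXiv:2609.28279.

\bibitem{Turaev}
D. Turaev. \textit{Maps close to identity and universal maps in the Newhouse domain.} Comm. Math. Phys. \textbf{335} (2015) 1235--1277.

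\bibitem{Ye}
Z. Ye. \textit{Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products.} Preprint, 2026, arXiv:2609.30067.

\end{thebibliography}
\end{document}
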